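\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Rakhmanov's theorem and Pell's equation on convex bodies]{Rakhmanov's theorem, Pell's equation and the equilibrium measure of a convex body}
\author{Claude}
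\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S\subset\R^n$ be a convex body and let $\mu$ be a measure on $S$ whose density is positive almost everywhere. We first prove a multivariate Rakhmanov theorem: the matrix coefficients in the three-term recurrence of $\mu$ commute asymptotically, and their joint limit distribution is that of the coefficients of a random extremal ellipse inscribed in $S$. For $n\geq2$ we then show that the mean square of the orthonormal polynomials of degree exactly $t$, multiplied by $\mu$, converges in total variation to the equilibrium measure of $S$. The hypothesis on $\mu$ is also necessary for this convergence. Consequently Lasserre's generalized Pell's equation, which is exact on the ball, the box and the simplex, holds asymptotically in $L^1$ on every convex body, degree by degree and generator by generator. We also obtain Szeg\H{o}-type limit theorems for moment matrices. No regularity of $\partial S$ or of $\mu$ is needed, whereas convexity cannot be dropped.
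\end{abstract}

\maketitle

\section{Introduction}

The first aim of this paper is to find the limit of the recurrence coefficients of orthogonal polynomials in several variables, on any convex body and for any weight that is positive almost everywhere.

The second aim is to determine what remains of the generalized Pell's equation of Lasserre \cite{lasserre} on a convex body that has none of the symmetries of the ball, the box or the simplex.

\subsection{The interval as a guiding example}
The Chebyshev polynomials satisfy
\[
T_t^2+(1-x^2)\,U_{t-1}^2=1,\qquad x\,T_t=\tfrac12T_{t+1}+\tfrac12T_{t-1}.
\]
Both identities come from the substitution $x=\frac12e^{\ii\theta}+\frac12e^{-\ii\theta}$, and for large degrees this structure is universal. Let $\mu$ be a measure on $[-1,1]$ with almost everywhere positive density, and let $xp_t=a_tp_{t+1}+b_tp_t+a_{t-1}p_{t-1}$ be the recurrence of its orthonormal polynomials. Rakhmanov's theorem \cite{rakhmanov} states that
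\begin{equation}\label{rakh-1}
a_t\to\tfrac12,\qquad b_t\to0 .
\end{equation}
It implies that $p_t^2\mu$ converges weakly to the equilibrium measure $dx/\pi\sqrt{1-x^2}$; see M\'at\'e, Nevai and Totik \cite{mnt}.

Now let $S=\{x\in\R^n:g(x)\geq0,\ g\in G\}$ be compact with nonempty interior, where $G\ni1$ is a finite set of nonzero polynomials. Let $\lambda_S$ be its equilibrium measure. Write $(P^\mu_\alpha)$ for orthonormal polynomials of a measure $\mu$, with $\deg P^\mu_\alpha=|\alpha|$, and $r(t):=\binom{n-1+t}{n-1}$ for the number of those of degree $t$. Put $t_g:=\lceil\deg(g)/2\rceil$ and $G_t:=\{g\in G:t_g\leq t\}$. In degree $t$, the generalized Pell's equation of \cite{lasserre} reads
\begin{equation}\label{pell}
\sum_{g\in G_t}\ \sum_{|\alpha|=t-t_g}g\,\big(P^{g\lambda_S}_\alpha\big)^2=\sum_{g\in G_t}r(t-t_g).
\end{equation}
Lasserre and Xu \cite{lasserre-xu} derived it from addition formulas for the ball, the box and the simplex, with suitable generators. It is not expected to hold on general sets. What \cite{lasserre} proves in general, under a Bernstein--Markov hypothesis, is a weak limit form of the \emph{sum} of \eqref{pell} over all degrees up to $t$. To separate one degree from the others, one needs a multivariate version of \eqref{rakh-1}.

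\subsection{Contribution}
Let $S\subset\R^n$ be any convex body, and let $\mu=w\,dx+\mu_s$ be a measure on $S$, with $\mu_s$ singular and $w>0$ almost everywhere.

(i) Multiplication by $x_i$ splits as $A_i+B_i+A_i^*$, where the three terms raise, preserve and lower the degree of orthogonal polynomials. An ellipse in $\R^n$ has the same form, $\gamma(\theta)=ae^{\ii\theta}+b+\bar ae^{-\ii\theta}$. We describe an explicit random ellipse inscribed in $S$, whose law does not depend on $\mu$, such that for every noncommutative polynomial $W$
\[
\frac1{r(t)}\sum_{|\alpha|=t}\la W(A,A^*,B)P^\mu_\alpha,P^\mu_\alpha\ra\ \longrightarrow\ \mathbb E\,W(a,\bar a,b).
\]
This is Theorem \ref{th-rakh}. For $n=1$ it is \eqref{rakh-1}.

(ii) If $n\geq2$, then (Theorem \ref{th-strong})
\begin{equation}\label{strong}
\frac1{r(t)}\sum_{|\alpha|=t}(P^\mu_\alpha)^2\,\mu\ \longrightarrow\ \lambda_S\quad\text{in total variation.}
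\end{equation}
In fact \eqref{strong} holds \emph{if and only if} $w>0$ almost everywhere. Hence the quotient of the two sides of \eqref{pell} tends to $1$ in $L^1(\lambda_S)$, for any choice of generators. Each generator even contributes an asymptotically constant term on its own. This is false on the interval, where $T_t^2$ oscillates and needs its partner $(1-x^2)U_{t-1}^2$.

(iii) We deduce Szeg\H{o}-type limit theorems for $\log\det$ of moment matrices, the criterion optimized in \cite{lasserre} (Corollary \ref{cor-szego}).

(iv) We compute the limit in some examples, and we give a nonconvex basic semi-algebraic set in $\R^2$ on which (i) and (ii) fail.

\smallskip
Earlier multivariate results concern the Christoffel function, that is, the sum over all $|\alpha|\leq t$. Its weak asymptotics on general sets are due to Berman, Boucksom and Witt Nystr\"om \cite{bbwn}. For pointwise asymptotics, obtained by comparison with model weights, see Kro\'o and Lubinsky \cite{kroo}. Such results do not reach a single degree, which makes up a fraction $O(1/t)$ of that sum. Rakhmanov's theorem is known for matrix coefficients of fixed size \cite{vanassche}, but here the size $r(t)$ is unbounded. To our knowledge, (i) and (ii) are new even for Lebesgue measure on a general convex polygon.

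Inscribed ellipses were used by Sarantopoulos \cite{sar} for Bernstein inequalities. Burns, Levenberg, Ma'u and R\'ev\'esz \cite{blmr} related them to $\lambda_S$, and their formula is our only input from pluripotential theory. We also borrow the idea of right limits from the theory of Jacobi matrices \cite{last-simon,remling}, and that of phase space measures from semiclassical analysis \cite{lions-paul}.

\section{Main results}

\subsection{Notation and definitions}
Throughout, $S\subset\R^n$ is compact and convex with nonempty interior, $d(x):=\operatorname{dist}(x,\partial S)$, and $C$ denotes constants that depend only on $S$. We write $s(t):=\binom{n+t}{n}$, and $z\cdot z':=\sum_iz_iz_i'$ without conjugation. Hilbert spaces are complex, inner products are linear in the first argument, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. Formulas that involve $n$-tuples are read componentwise.

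\begin{ass}\label{ass}
The finite positive Borel measure $\mu$ on $S$ has Lebesgue decomposition $\mu=w\,dx+\mu_s$ with $w>0$ almost everywhere on $S$.
\end{ass}

\subsubsection*{Recurrence coefficients}
Let $\Pi_t$ be the orthogonal projection of $L^2(\mu)$ onto the polynomials of degree at most $t$, and let $K_t(x,y)$ be its kernel. The projection $E_t:=\Pi_t-\Pi_{t-1}$ has rank $r(t)\sim t^{n-1}/(n-1)!$. Let $X_i$ be multiplication by $x_i$, and put
\[
A_i:=\sum_tE_{t+1}X_iE_t,\qquad B_i:=\sum_tE_tX_iE_t .
\]
The three-term recurrence \cite{dunkl-xu} is the identity $X=A+B+A^*$. The $A_i$ commute with each other because the $X_i$ do. The Christoffel--Darboux formula is
\begin{equation}\label{cd}
[X,\Pi_t]=AE_t-E_tA^* .
\end{equation}
Conjugating $X$ by the unitary operator $\sum_te^{\ii t\theta}E_t$ gives
\[
X(\theta):=Ae^{\ii\theta}+B+A^*e^{-\ii\theta}.
\]
Hence $f(X(\theta))\geq0$ for every affine function $f$ that is nonnegative on $S$.

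A \emph{word} is a finite product of the letters $A_i,A_i^*,B_i$. Its \emph{degree} is the number of letters $A_i$ minus the number of letters $A_i^*$. The words span a unital $*$-algebra $\cA$ of operators on $L^2(\mu)$. We call a unital $*$-representation of $\cA$ on a Hilbert space \emph{positive} if it maps nonnegative operators to nonnegative operators. We keep the same letters for the represented operators.

\subsubsection*{Inscribed ellipses}
An \emph{ellipse} is a map $\gamma(\theta)=ae^{\ii\theta}+b+\bar ae^{-\ii\theta}$ with $a\in\C^n$ and $b\in\R^n$; it may be degenerate. For a word $W$, let $W(\gamma)$ be the number obtained by substituting $a,\bar a,b$ for $A,A^*,B$.

Let $\cE$ be the compact convex set of ellipses with values in $S$, and let $I\subset\C^n$ be the set of their coefficients $a$. The set $I$ is convex and invariant under multiplication by $e^{\ii\theta}$. In a positive representation, every unit vector $\phi$ defines an ellipse
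\begin{equation}\label{mean}
\gamma^\phi(\theta):=\la X(\theta)\phi,\phi\ra,\qquad\gamma^\phi\in\cE .
\end{equation}
For $x\in S$ and $\xi\in\R^n$ let
\begin{equation}\label{h}
h(x,\xi):=\max\{\,\xi\cdot\gamma'(0):\ \gamma\in\cE,\ \gamma(0)=x\,\}.
\end{equation}
This function is nonnegative and concave in $x$. It is a norm in $\xi$ when $x\in\inte S$, and it is continuous on $\inte S\times\R^n$.

\subsubsection*{Equilibrium measure}
Write $\omega=(x,\xi)$ for points of $\R^{2n}$, and set
\[
dm:=\frac{n!}{(2\pi)^n}\,dx\,d\xi,\qquad D:=\{(x,\xi)\in\inte S\times\R^n:\ h(x,\xi)\leq1\}.
\]
The equilibrium measure is the probability measure $\lambda_S=(2\pi)^{-n}(dd^cV_S)^n$, where $V_S$ is Siciak's extremal function. Theorems 1.1 and 4.1 of \cite{blmr} state that
\begin{equation}\label{blmr}
\lambda_S\ \text{ is the $x$-marginal of }\ m|_D .
\end{equation}
In particular $m(D)=1$, and $\lambda_S$ is equivalent to Lebesgue measure on $S$.

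Let $\nu$ be the image of $m|_D$ under $(x,\xi)\mapsto(x,\xi/h(x,\xi))$. It is a probability measure with $x$-marginal $\lambda_S$. Call $\omega$ \emph{regular} if $x\in\inte S$, $h(\omega)=1$, and the gradient $v=v(\omega):=\nabla_\xi h(\omega)$ exists. Then $\xi\cdot v=1$, and every maximizer in \eqref{h} has $\gamma'(0)=v$. The measure $\nu$ is carried by the regular points. The divergence theorem in $\xi$ gives
\begin{equation}\label{div}
\frac1n\int_D\vartheta(x)\,\nabla_\xi\chi\,dm=\int\vartheta(x)\,\chi\,v\,d\nu,\qquad \chi\in C_c^\infty(\R^{2n}),\ \vartheta\in L^\infty(\R^n).
\end{equation}

\subsubsection*{Wave packets}
Under Assumption \ref{ass}, choose a Borel set $S_0\subset S$ of full Lebesgue measure such that $\mu_s(S_0)=0$ and $0<w<\infty$ on $S_0$. Define $J:L^2(\R^n)\to L^2(\mu)$ by $Jf:=1_{S_0}f/\sqrt w$. This is a partial isometry, and $JJ^*$ is multiplication by $1_{S_0}$. Put
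\[
\Gamma_t(y):=\pi^{-n/4}\,t^{n/3}\exp(-t^{4/3}|y|^2/2),\qquad
e_\omega:=J\big(y\mapsto\Gamma_t(y-x)\,e^{\ii t\xi\cdot y}\big).
\]
The dependence of $e_\omega$ on $t$ is left implicit. We have $\|e_\omega\|\leq1$ and $\nabla_\xi e_\omega=\ii tXe_\omega$. For $u\in L^2(\mu)$, Plancherel's theorem in $\xi$ gives
\begin{equation}\label{planch}
\begin{aligned}
\frac{t^n}{n!}\int|\la u,e_\omega\ra|^2\,dm&=\|J^*u\|^2,\\
\frac{t^n}{n!}\int|\la u,(X_i-x_i)e_\omega\ra|^2\,dm&\leq t^{-4/3}\|u\|^2 .
\end{aligned}
\end{equation}

\subsection{Outline}
Section \ref{sec-prelim} describes the maximizers in \eqref{h}, and shows that polynomials of degree at most $t$ asymptotically fill the phase space region $D$.

In Section \ref{sec-rakh} we differentiate this last statement in $\xi$. By \eqref{cd}, the derivative involves only the degrees $t$ and $t+1$, and it prescribes the flux between them. Convexity bounds the flux that $r(t)$ polynomials can carry, and this bound turns out to be attained. The case of equality yields the Rakhmanov theorem.

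In Section \ref{sec-pell} we use the same flux identity with rapidly oscillating test functions, and obtain convergence in total variation.

\subsection{Preliminary results}\label{sec-prelim}
The first lemma is the dual of problem \eqref{h}. Part (c) is a dual form of \cite[Proposition 3.2]{blmr}.

\begin{lemma}\label{contact}
Let $x\in\inte S$ and $h(x,\xi)=1$, and let $\gamma_0$ be a maximizer in \eqref{h}, with coefficient $a_0\in I$. There are a vector $\eta$ with $|\eta|\leq1/d(x)$, finitely many angles $\theta_k\in(0,2\pi)$, and nonzero affine functions $f_k$ with $f_k\geq0$ on $S$ and $f_k(\gamma_0(\theta_k))=0$, such that
\begin{equation}\label{farkas}
1+\eta\cdot(\gamma(0)-x)-\xi\cdot\gamma'(0)=\sum_kf_k(\gamma(\theta_k))\quad\text{for every ellipse }\gamma .
\end{equation}
Moreover, with $q_k:=(1-\cos\theta_k)f_k$:

{\rm(a)} $\sum_kq_k=1$ identically, and $\sum_k\sin\theta_k\,\nabla f_k=-\xi$.

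{\rm(b)} The vectors $p,p'$ with entries $p_k:=\sqrt{q_k(x)}$ and $p_k':=-p_k\cot(\theta_k/2)$ are orthonormal.

{\rm(c)} The vector $\ell:=-2\sum_ke^{\ii\theta_k}\nabla q_k$ satisfies $\ell\cdot a_0=1$ and $|\ell\cdot a|\leq1$ for all $a\in I$.
\end{lemma}

\begin{proof}
Let $\eta$ be a supergradient of $h(\cdot,\xi)$ at $x$. Then $0\leq h(y,\xi)\leq1+\eta\cdot(y-x)$ on $S$. This gives the bound on $\eta$, and shows that the left side of \eqref{farkas} is nonnegative on $\cE$.

The set $\cE$ is defined by the inequalities $f(\gamma(\theta))\geq0$, where $f$ is affine, $f\geq0$ on $S$ and $f(x)=1$. These affine functions of $\gamma$ form a compact set that contains the constant $1$. They all equal $1$ at the constant ellipse $x$, so they generate a closed convex cone. Farkas' lemma now gives \eqref{farkas}. The left side vanishes at $\gamma_0$, so $f_k(\gamma_0(\theta_k))=0$. Since $f_k(x)>0$, we have $\theta_k\neq0$.

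Substitute $\gamma=x+y\sin\theta+y'(1-\cos\theta)$ in \eqref{farkas}. We obtain $\sum f_k(x)=1$, the second identity in (a), and $\sum\nabla q_k=0$. Thus $\sum q_k$ is a constant $c$. Each $q_k\circ\gamma_0$ is a nonnegative trigonometric polynomial of degree one that vanishes at $\theta_k$. Therefore
\[
q_k(\gamma_0(\theta))=\big(p_k\cos(\theta/2)+p_k'\sin(\theta/2)\big)^2 .
\]
Summing over $k$ gives $|p|^2=|p'|^2=c$ and $p\cdot p'=0$. As $p_k^2+p_k'^2=2f_k(x)$, we get $c=1$.

Finally, for $\gamma\in\cE$ we have $1-\re(\ell\cdot a)=\sum q_k(\gamma(\theta_k))\geq0$, with equality at $\gamma_0$. Part (c) follows because $I$ is rotation invariant.
\end{proof}

\begin{lemma}\label{unique}
Let $\omega$ be regular.

{\rm(a)} Problem \eqref{h} has a unique maximizer $\gamma_\omega(\theta)=ae^{\ii\theta}+b+\bar ae^{-\ii\theta}$, and no other translate of $\gamma_\omega$ belongs to $\cE$.

{\rm(b)} If $u\in\C^n$ and $a+\zeta u\in I$ for all complex $|\zeta|\leq1$, then $u=0$.

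{\rm(c)} If $n\geq2$, then $\re a$ and $\im a$ are linearly independent for $\nu$-almost every $\omega$.
\end{lemma}

The proof is in Section \ref{appendix}. By uniqueness and compactness, $\gamma_\omega$ is continuous on the set of regular points. \emph{The random ellipse of the introduction is $\gamma_\omega$, with $\omega$ distributed according to $\nu$.}

The next lemma turns extremality of a mean value into an eigenvalue equation.

\begin{lemma}\label{rigid}
Let $\omega$ be regular, and let $a,b$ be the coefficients of $\gamma_\omega$. In a positive representation of $\cA$, let $\psi$ be a unit vector with $X\psi=x\psi$ and $\la X'(0)\psi,\psi\ra=v$. Then $A\psi=a\psi$ and $A^*\psi=\bar a\psi$.
\end{lemma}

\begin{proof}
The ellipse $\gamma^\psi$ of \eqref{mean} is a maximizer in \eqref{h}, so $\gamma^\psi=\gamma_\omega$. Hence the components of $u:=(A-a)\psi$ and $u':=(A^*-\bar a)\psi$ are orthogonal to $\psi$. Since $(B-b)\psi=-u-u'$,
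\begin{equation}\label{factor}
(X(\theta)-\gamma_\omega(\theta))\psi=(1-e^{-\ii\theta})(e^{\ii\theta}u-u').
\end{equation}
Fix a unit vector $\phi\perp\psi$ and put $z(\theta):=\la e^{\ii\theta}u-u',\phi\ra$. We claim that
\[
\frac{\gamma_\omega(\theta)+2\re\big(\zeta(1-e^{-\ii\theta})z(\theta)\big)+\tau^2\gamma^\phi(\theta)}{1+\tau^2}\in S\qquad\text{whenever }|\zeta|\leq\tau .
\]
For $|\zeta|=\tau$ this is \eqref{mean} for the normalization of $\psi+\bar\zeta\phi$. The general case follows by convexity.

Choose $\kappa>0$ such that $\gamma_\omega(\theta)\in\inte S$ on the arc $|1-e^{-\ii\theta}|\leq\kappa$. For small $c\in\C$ and $\tau:=|c|/\kappa$, the ellipse $(\gamma_\omega+2\re(cz)+\tau^2\gamma^\phi)/(1+\tau^2)$ belongs to $\cE$. On the arc this holds because $c$ is small. Off the arc, take $\zeta=c/(1-e^{-\ii\theta})$. Consequently
\begin{equation}\label{star}
a+\frac{c\,\la(A-a)\psi,\phi\ra+\tau^2\la(A-a)\phi,\phi\ra}{1+\tau^2}\in I\qquad\text{for all small }c\in\C .
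\end{equation}

Consider pairs $(\Lambda,\cH')$, where $\Lambda$ is a complex subspace of $\C^n$ and $\cH'\ni\psi$ is a closed subspace invariant under all $A_i$ and $A_i^*$, such that $\la(A-a)\phi,\phi'\ra\in\Lambda$ for all $\phi,\phi'\in\cH'$. Choose a pair with $\dim\Lambda$ minimal. It suffices to show that $\Lambda=\{0\}$, since then $A=a$ and $A^*=\bar a$ on $\cH'$.

Suppose that $\Lambda\neq\{0\}$. By Lemma \ref{unique}(b), the convex set $(I-a)\cap\Lambda$ is not a neighborhood of $0$ in $\Lambda$. So there is a complex linear form $l\neq0$ on $\Lambda$ with $\re l\leq0$ on this set. Extend $l$ to $\C^n$ and let $N$ be the restriction of $l(A-a)$ to $\cH'$.

The first order term in $c$ in \eqref{star} shows that $\la N\psi,\phi\ra=0$ for all $\phi\in\cH'$ orthogonal to $\psi$. Hence $N\psi=0$. By \eqref{mean} we have $N+N^*\leq0$, which implies $\ker N=\ker N^*$. Since $N$ commutes with the $A_i$, this kernel is invariant under all $A_i$ and $A_i^*$. The pair $(\Lambda\cap\ker l,\ker N)$ contradicts minimality.
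\end{proof}

We now approximate wave packets by polynomials. The construction uses the classical lift of a simplex to a sphere by square roots; see \cite{dunkl-xu}.

\begin{lemma}\label{bulk}
Under Assumption \ref{ass}, for each fixed $j\in\Z$ the functions $\omega\mapsto\|\Pi_{t+j}e_\omega\|^2$ converge to $1_D$ in $L^1(m)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
These functions take values in $[0,1]$. By \eqref{planch} their integrals are at most $n!\,s(t+j)/t^n$, which tends to $1=m(D)$. So it suffices to prove convergence to $1$ almost everywhere on $D$.

By Lebesgue's differentiation theorem, almost every $x\in S_0\cap\inte S$ satisfies
\begin{equation}\label{leb}
\int\Gamma_t(y-x)^2\,d\big|\mu-w(x)\,dy\big|(y)\to0 .
\end{equation}
Fix such an $x$, and let $\omega=(x,\tau\xi)$ with $h(x,\xi)=1$ and $0<\tau<1$. With the notation of Lemma \ref{contact}, define
\[
Z(y):=\sum_k(p_k+\ii p_k')\sqrt{q_k(y)},\qquad y\in S .
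\]
Parts (a) and (b) of that lemma give $Z(x)=1$ and $\nabla Z(x)=\ii\xi/2$. They also give $|Z|\leq1$ on $S$, for every choice of signs of the square roots.

Let $N:=\lfloor\tau t\rfloor$ and expand $Z^{2N}=\sum_F\sqrt{q_F}\,R_F$. Here $F$ runs over sets of indices, $q_F:=\prod_{k\in F}q_k$, and $R_F$ is a polynomial of degree at most $N$. Each term is a signed average of $Z^{2N}$ over the choices of signs, so $|\sqrt{q_F}\,R_F|\leq1$ on $S$. Therefore the polynomials
\[
Z_t:=\sum_Fq_FR_F\big/\sqrt{q_F(x)}
\]
have degree at most $N+O(1)$, are uniformly bounded on $S$, and satisfy $Z_t(y)=Z(y)^{2N}+O(|y-x|)$. It follows that $Z_t(y)=e^{\ii t\tau\xi\cdot(y-x)}+o(1)$ uniformly for $|y-x|\leq t^{-3/5}$. Outside this ball, $\Gamma_t(y-x)$ is smaller than any power of $1/t$.

The entire function $\exp(-t^{4/3}z^2/2)$ is bounded by $\sqrt e$ on the strip $|\im z|\leq t^{-2/3}$. By Bernstein's theorem on Chebyshev expansions of analytic functions, there are polynomials $\widetilde\Gamma_t$ of degree $O(t^{3/4})$ with $\widetilde\Gamma_t-\Gamma_t(\cdot-x)\to0$ uniformly on $S$.

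Let $\tilde e(y):=w(x)^{-1/2}\,\Gamma_t(y-x)\,e^{\ii t\tau\xi\cdot y}$. Since $(\sqrt{w(y)}-\sqrt{w(x)})^2\leq|w(y)-w(x)|$, \eqref{leb} gives $\|\tilde e-e_\omega\|\to0$ in $L^2(\mu)$. Also $\|e_\omega\|\to1$. By the estimates above, the polynomial $w(x)^{-1/2}e^{\ii t\tau\xi\cdot x}\,\widetilde\Gamma_tZ_t$ differs from $\tilde e$ by $o(1)$ in $L^2(\mu)$. Its degree is at most $t+j$ for large $t$. Hence $\|\Pi_{t+j}e_\omega\|\to1$.
\end{proof}

\begin{lemma}\label{layer}
For all $\varepsilon>0$ we have $\lambda_S(\{x\in S:d(x)\leq\varepsilon\})\leq C\sqrt\varepsilon$.
\end{lemma}

The proof is in Section \ref{appendix}. We will need the exact exponent $1/2$.

\subsection{A multivariate Rakhmanov theorem}\label{sec-rakh}
For $R\in\cA$ and $j,k\in\Z$, consider the complex measures on $\R^{2n}$
\[
d\sigma^t_{R,j,k}(\omega):=\frac tn\,\la RE_{t+j}e_\omega,E_{t+k}e_\omega\ra\,dm(\omega).
\]

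\begin{thm}\label{th-rakh}
Let $S\subset\R^n$ be a convex body, $n\geq1$, and let Assumption \ref{ass} hold. Then for every word $W$,
\begin{equation}\label{eq-rakh}
\lim_{t\to\infty}\frac1{r(t)}\tr(E_tW)=\int W(\gamma_\omega)\,d\nu(\omega).
\end{equation}
Moreover, if $W$ has degree $k-j$, then for every bounded continuous $\chi$ on $\R^{2n}$,
\begin{equation}\label{micro}
\lim_{t\to\infty}\int\chi\,d\sigma^t_{W,j,k}=\int\chi(\omega)\,W(\gamma_\omega)\,d\nu(\omega).
\end{equation}
\end{thm}

In particular, if $R$ is the commutator of any two of the operators $A_i,A_i^*,B_i$, then \eqref{eq-rakh} applied to $R^*R$ gives $\|RE_t\|_\HS^2=o(r(t))$.

\begin{proof}
\emph{Step 1: passing to a limit.} By \eqref{planch},
\begin{equation}\label{mass}
\sigma^t_{R,j,k}(\R^{2n})=\frac{(n-1)!}{t^{n-1}}\tr(E_{t+k}RE_{t+j}JJ^*).
\end{equation}
So the positive measures $\sigma^t_{1,j,j}$ have mass at most $1+o(1)$. In addition,
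\begin{equation}\label{dom}
|\sigma^t_{R,j,k}|\leq\|R\|\,(\sigma^t_{1,j,j}+\sigma^t_{1,k,k}).
\end{equation}
There are countably many words. Hence every sequence of degrees has a subsequence along which all the $\sigma^t_{R,j,k}$ converge, against compactly supported continuous functions, to measures $\sigma_{R,j,k}$. It suffices to prove \eqref{micro} along such a subsequence.

By Besicovitch's differentiation theorem, for $\nu$-almost every $\omega$ all the derivatives $d\sigma_{R,j,k}/d\nu(\omega)$ exist, as limits of quotients over shrinking balls. They are the densities of the absolutely continuous parts. Fix such a regular $\omega$. On formal finite sums $\sum_jR_j\psi_j$ with $R_j\in\cA$, define
\[
\la R\psi_j,R'\psi_k\ra:=\frac{d\sigma_{R'^*R,j,k}}{d\nu}(\omega).
\]
Nonnegativity survives both limits. So this form is positive semidefinite, and after taking the quotient and completing we get a positive representation of $\cA$ on a Hilbert space $\cH$. It is an orthogonal sum $\cH=\bigoplus_j\cH_j$, where $\cH_j$ is spanned by the vectors $W\psi_k$ with $k+\deg W=j$. We have
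\begin{equation}\label{norms}
\int\|\psi_j\|^2\,d\nu(\omega)\leq1\qquad(j\in\Z).
\end{equation}

We claim that for $\nu$-almost every $\omega$ and all $j$,
\begin{align}
A\psi_{j-1}+B\psi_j+A^*\psi_{j+1}&=x\psi_j,\label{rec}\\
-2\im c_j&=v,\qquad\text{where }c_j:=\la A\psi_j,\psi_{j+1}\ra .\label{flux}
\end{align}
Before the limit, the difference of the two sides of \eqref{rec} is $E_{t+j}(X-x)e_\omega$. By \eqref{planch}, $t\int\|E_{t+j}(X_i-x_i)e_\omega\|^2dm\to0$. Expanding the square and passing to densities gives \eqref{rec}. Next, by \eqref{cd},
\[
\nabla_\xi\|\Pi_{t+j}e_\omega\|^2=\ii t\,\la[\Pi_{t+j},X]e_\omega,e_\omega\ra=2t\im\la AE_{t+j}e_\omega,E_{t+j+1}e_\omega\ra .
\]
Integrate by parts against a real $\chi\in C_c^\infty$, and use Lemma \ref{bulk} and \eqref{div}:
\[
-2\im\int\chi\,d\sigma^t_{A,j,j+1}=\frac1n\int\|\Pi_{t+j}e_\omega\|^2\,\nabla_\xi\chi\,dm\ \longrightarrow\ \int\chi\,v\,d\nu .
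\]
This proves \eqref{flux}.

\smallskip
\emph{Step 2: the flux bound is attained.} Apply Lemma \ref{contact} at $\omega$. By \eqref{farkas},
\begin{equation}\label{H}
H:=1+\eta\cdot(X-x)-\xi\cdot X'(0)=\sum_kf_k(X(\theta_k))\geq0 .
\end{equation}
For a finitely supported real sequence $\rho$, put $\psi_\rho:=\sum_j\rho_j\psi_j$. Equations \eqref{rec} and \eqref{flux} give
\begin{align*}
\la(X-x)\psi_\rho,\psi_\rho\ra&=-\sum_j(\rho_{j+1}-\rho_j)^2\re c_j,\\
\la X'(0)\psi_\rho,\psi_\rho\ra&=v\sum_j\rho_j\rho_{j+1}.
\end{align*}
The first identity is the usual ground state representation. So the nonnegative quadratic form $\fq(\rho):=\la H\psi_\rho,\psi_\rho\ra$ equals
\begin{equation}\label{q}
\fq(\rho)=\sum_j\rho_j^2\,(\|\psi_j\|^2-1)+\sum_j\big(\tfrac12-\eta\cdot\re c_j\big)(\rho_{j+1}-\rho_j)^2 .
\end{equation}
By \eqref{norms}, $\sum_j\|\psi_j\|^2/(1+j^2)<\infty$ almost everywhere. Hence these formulas extend to exponentially decaying $\rho$.

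Let $M\geq1$ run over the powers of $2$, and put
\[
\rho^M_j:=e^{-|j|/M},\qquad N_M:=\sum_j(\rho^M_j)^2,\qquad F_M(\omega):=\sum_j(\rho^M_j)^2(\|\psi_j\|^2-1).
\]
Then $M\leq N_M\leq2M$, and $\int F_M\,d\nu\leq0$ by \eqref{norms}. We claim that along a subsequence of $M$,
\begin{equation}\label{null}
F_M\to0\quad\text{and}\quad\fq(\rho^M)\to0\qquad\nu\text{-almost everywhere.}
\end{equation}
The difficulty is that $\eta$ need not be $\nu$-integrable.

We have $|\rho^M_{j+1}-\rho^M_j|\leq\frac2M\min(\rho^M_j,\rho^M_{j+1})$ and $|c_j|\leq C(\|\psi_j\|^2+\|\psi_{j+1}\|^2)$. Put $L(\omega):=C/d(x)$ with $C$ large enough. Then \eqref{q} gives
\begin{equation}\label{qbound}
0\leq\fq(\rho^M)\leq F_M+\frac L{M^2}(F_M+4M)=\Big(1+\frac L{M^2}\Big)(F_M+R_M),
\end{equation}
where $R_M:=4ML/(M^2+L)\leq4\min(M,L/M)$. Lemma \ref{layer} gives $\nu(L\geq u)\leq Cu^{-1/2}$ for all $u>0$. Therefore
\begin{equation}\label{tails}
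\int_{L\leq\delta M^2}R_M\,d\nu+\int_{L\geq M^2/\delta}R_M\,d\nu\leq C\sqrt\delta\qquad(0<\delta\leq1).
\end{equation}
Taking $\delta=1$, we see that the nonnegative functions $F_M+R_M$ have bounded integrals. By Fatou's lemma, $\Delta:=\liminf_M(F_M+R_M)$ is integrable. By \eqref{qbound}, $\liminf_M\fq(\rho^M)\leq\Delta$.

Fix $M\geq2$, and note that $\rho^{M/2}=(\rho^M)^2$. By dominated convergence, the bilinear form of $\fq$ satisfies $\fq(\rho^{M'},\rho^{M/2})\to F_M$ as $M'\to\infty$. The Cauchy--Schwarz inequality for $\fq$ then gives
\[
F_M^2\leq\Delta\cdot\fq(\rho^{M/2}).
\]
Where $F_M\leq0$ we have $F_{M/2}\leq F_M+N_M\leq2M$, so $\fq(\rho^{M/2})\leq2M+16L/M$ by \eqref{qbound}. Thus on the set $\Omega:=\{\delta M^2<L<M^2/\delta\}$, the negative part of $F_M$ satisfies $F_M^-\leq(18M\Delta/\delta)^{1/2}$. It follows that
\[
\Big(\int_\Omega F_M^-\,d\nu\Big)^2\leq\frac{18M}\delta\,\nu(L>\delta M^2)\int_{L>\delta M^2}\Delta\,d\nu\leq\frac C{\delta^{3/2}}\int_{L>\delta M^2}\Delta\,d\nu .
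\]
The right side tends to $0$ as $M\to\infty$. Outside $\Omega$ we use $F_M^-\leq R_M$ and \eqref{tails}. Since $\delta$ is arbitrary, $\int|F_M|\,d\nu\leq2\int F_M^-\,d\nu\to0$. A subsequence of $F_M$ tends to $0$ almost everywhere, and \eqref{qbound} gives \eqref{null}.

\smallskip
\emph{Step 3: an exact shift.} Fix $\omega$ satisfying \eqref{null}, and let $a,b$ be the coefficients of $\gamma_\omega$. Put
\[
u_j:=A\psi_{j-1}-a\psi_j,\qquad u_j':=A^*\psi_{j+1}-\bar a\psi_j .
\]
By \eqref{rec}, $(B-b)\psi_j=-u_j-u_j'$. Each summand in \eqref{H} is bounded and nonnegative, so \eqref{null} implies
\[
\nabla f_k\cdot\big(X(\theta_k)-\gamma_\omega(\theta_k)\big)\psi_{\rho^M}=f_k(X(\theta_k))\,\psi_{\rho^M}\to0 .
\]
Take the component in $\cH_j$ and use $\rho^M\to1$ pointwise. Factoring as in \eqref{factor}, and using $\theta_k\neq0$, we obtain
\[
\nabla q_k\cdot(e^{\ii\theta_k}u_j-u_j')=0\qquad\text{for all }j,k .
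\]
Recall that $\sum_k\nabla q_k=0$. Summing over $k$ gives $\ell\cdot u_j=0$, and summing with weights $e^{-\ii\theta_k}$ gives $\bar\ell\cdot u_j'=0$. Since $\ell\cdot a=1$, the operator $Y:=\ell\cdot A$ satisfies
\[
Y\psi_j=\psi_{j+1},\qquad Y^*\psi_{j+1}=\psi_j .
\]
So $\|\psi_j\|$ does not depend on $j$, and $F_M\to0$ forces $\|\psi_j\|=1$.

By \eqref{mean} and Lemma \ref{contact}(c), the numerical radius of $Y$ is at most $1$. Berger's power inequality \cite{pearcy} says that the same is then true of every power $Y^k$. Hence $\|Y^k\|\leq2$. Since $Y$ commutes with the $A_i$, we have $Yu_j=u_{j+1}$ and $Y^*u'_{j+1}=u'_j$. Therefore
\begin{equation}\label{mono}
\|u_j\|\leq2\|u_{j-k}\|,\qquad\|u'_j\|\leq2\|u'_{j+k}\|\qquad(k\geq0).
\end{equation}

\smallskip
\emph{Step 4: identification of the limit.} By \eqref{rec} and \eqref{flux}, the unit vectors $\phi_M:=\psi_{\rho^M}/\sqrt{N_M}$ satisfy $(X-x)\phi_M\to0$ and $\la X'(0)\phi_M,\phi_M\ra\to v$. Along a subsequence, the states $R\mapsto\la R\phi_M,\phi_M\ra$ converge on $\cA$. The GNS representation of the limit state is positive, and its cyclic vector satisfies the hypotheses of Lemma \ref{rigid}. Hence $(A-a)\phi_M\to0$ and $(A^*-\bar a)\phi_M\to0$. Since $\sum_j(\rho^M_{j+1}-\rho^M_j)^2\to0$, this means that
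\[
\sum_j(\rho_j^M)^2\big(\|u_j\|^2+\|u_j'\|^2\big)=o(M).
\]
By \eqref{mono}, a single nonzero $u_j$ or $u_j'$ would make this sum at least a positive multiple of $M$. So for almost every $\omega$ and all $j$,
\[
A\psi_j=a\psi_{j+1},\qquad A^*\psi_{j+1}=\bar a\psi_j,\qquad B\psi_j=b\psi_j .
\]
Thus $d\sigma_{W,j,k}/d\nu=W(\gamma_\omega)$ when $W$ has degree $k-j$.

\smallskip
\emph{Step 5: no mass is lost.} We have shown that $\sigma_{1,j,j}\geq\nu$, while $\sigma^t_{1,j,j}$ has mass at most $1+o(1)$. Hence $\sigma_{1,j,j}=\nu$, and the measures $\sigma^t_{1,j,j}$ are tight. By \eqref{dom}, the $\sigma^t_{W,j,k}$ are tight too, and their limits are absolutely continuous with respect to $\nu$. This proves \eqref{micro}.

For $W=1$ and $\chi=1$, \eqref{micro} and \eqref{mass} give
\begin{equation}\label{JJ}
\|E_t(1-JJ^*)\|^2_\HS=o(r(t)).
\end{equation}
Finally take $\chi=1$, $k=0$ and $j=-\deg W$. Then $E_tWE_{t+j}=E_tW$, and \eqref{JJ} lets us drop $JJ^*$ in \eqref{mass}. This yields \eqref{eq-rakh}.
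\end{proof}

\subsection{Strong asymptotics and Pell's equation}\label{sec-pell}

\begin{thm}\label{th-strong}
Let $S\subset\R^n$ be a convex body with $n\geq2$. Let $\mu=w\,dx+\mu_s$ be a finite positive Borel measure on $S$ with nonsingular moment matrices. Then
\[
\frac1{r(t)}\sum_{|\alpha|=t}(P^\mu_\alpha)^2\,\mu\ \longrightarrow\ \lambda_S\quad\text{in total variation}
\]
if and only if $w>0$ almost everywhere on $S$.
\end{thm}

\begin{proof}
If $w$ vanishes on a set of positive Lebesgue measure, then some $\mu$-null set has positive $\lambda_S$-measure, and convergence fails.

Conversely, let Assumption \ref{ass} hold. Let $\varphi_t:S\to[-1,1]$ be arbitrary Borel functions, extended by zero to $\R^n$. We must show that $r(t)^{-1}\tr(E_t\varphi_t)-\int\varphi_t\,d\lambda_S\to0$. It suffices to do so along any free ultrafilter, and all limits below are taken along it. Let $\vartheta$ be the weak-$\star$ limit of $\varphi_t$ in $L^\infty(\R^n)$. Since $\lambda_S$ has a density, the goal is
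\begin{equation}\label{goal}
\lim\frac1{r(t)}\tr(E_t\varphi_t)=\int\vartheta\,d\lambda_S .
\end{equation}

\emph{Step 1: a limit operator.} For $\chi\in C_b(\R^{2n})$ let
\[
\Op(\chi):=\frac{t^n}{n!}\int\chi(\omega)\,\la\,\cdot\,,e_\omega\ra\,e_\omega\,dm(\omega).
\]
By \eqref{planch} we have $\|\Op(\chi)\|\leq\|\chi\|_\infty$, $\Op(1)=JJ^*$, and $\|[X_i,\Op(\chi)]\|\leq2t^{-2/3}\|\chi\|_\infty$. For a word $W$ and $\chi,\tilde\chi\in C_b$, \eqref{planch} also gives
\[
\|E_tW\Op(\chi)-E_t\Op(\tilde\chi)\|_\HS^2\leq\frac{t^n}{n!}\int\|\chi\,E_tWe_\omega-\tilde\chi\,E_te_\omega\|^2\,dm .
\]
Expand the square and apply \eqref{micro}. Writing $W(\gamma)$ for the function $\omega\mapsto W(\gamma_\omega)$, we get
\begin{equation}\label{symbol}
\lim\frac1{r(t)}\|E_tW\Op(\chi)-E_t\Op(\tilde\chi)\|_\HS^2\leq\|W(\gamma)\chi-\tilde\chi\|^2_{L^2(\nu)} .
\end{equation}
The case $W=1$, $\tilde\chi=0$ shows that there is a contraction $\cT$ on $L^2(\nu)$ with
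\[
\la\cT\chi,\chi'\ra=\lim\frac1{r(t)}\la E_t\Op(\chi)\varphi_t,\,E_t\Op(\chi')\ra_\HS\qquad(\chi,\chi'\in C_b).
\]
Since $C_b$ is dense in $L^2(\nu)$, \eqref{symbol} then gives, for all words $W,W'$,
\begin{equation}\label{T}
\big\la\cT\big(W(\gamma)\chi\big),W'(\gamma)\chi'\big\ra=\lim\frac1{r(t)}\la E_tW\Op(\chi)\varphi_t,\,E_tW'\Op(\chi')\ra_\HS .
\end{equation}

\emph{Step 2: $\cT$ commutes with $a$ and $\bar a$.} Words of degree zero commute with $E_t$. So by \eqref{T}, $\cT$ commutes with multiplication by $b_i$ and by $a_i\bar a_k$. Next, $X_i$ commutes with $\varphi_t$, and it commutes with $\Op(\chi)$ up to $o(1)$ in norm. So by \eqref{T}, $\cT$ commutes with multiplication by $x_i=a_i+b_i+\bar a_i$. By the spectral theorem, $\cT$ commutes with every bounded Borel function of $\re a=(x-b)/2$ and of the matrix $(a_i\bar a_k)$.

This matrix determines $a$ up to a factor $e^{\ii\theta}$. When $\re a$ and $\im a$ are linearly independent, the vector $\re(e^{\ii\theta}a)$ determines that factor. By Lemma \ref{unique}(c), $a$ is therefore $\nu$-almost everywhere a Borel function of these data. Hence $\cT$ commutes with $a$, with $\bar a$, and with $v=\ii(a-\bar a)$. This is the only place where $n\geq2$ is used.

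\smallskip
\emph{Step 3: the flux identity.} Let $\chi\in C_c^\infty$. Integration by parts in $\xi$ gives $\ii t\,[\Op(\chi),X]=\Op(\nabla_\xi\chi)$. Note also that $\Op(\chi)\varphi_tJJ^*=\Op(\chi)\varphi_t$. By Step 2, \eqref{T} and \eqref{cd},
\begin{align*}
\int\cT(v\chi)\,d\nu&=\ii\,\la\cT\chi,\bar a\ra-\ii\,\la\cT(\bar a\chi),1\ra
=\lim\frac{\ii}{r(t)}\tr\big([X,\Pi_t]\Op(\chi)\varphi_t\big)\\
&=\lim\frac1{t\,r(t)}\tr\big(\Pi_t\Op(\nabla_\xi\chi)\varphi_t\big)
=\lim\frac1n\int\la\varphi_t\Pi_te_\omega,e_\omega\ra\,\nabla_\xi\chi\,dm .
\end{align*}
By Lemma \ref{bulk}, $\int\|\Pi_te_\omega-1_D(\omega)e_\omega\|^2dm\to0$. Moreover $\la\varphi_te_\omega,e_\omega\ra=(\Gamma_t^2*\varphi_t)(x)$, and this function tends weak-$\star$ to $\vartheta$. With \eqref{div} we conclude that
\[
\int\cT(v\chi)\,d\nu=\int\vartheta(x)\,v\chi\,d\nu .
\]
The vector field $v$ is bounded and never vanishes, so the functions $v_i\chi$ span a dense subspace of $L^2(\nu)$. Hence $\la\cT1,1\ra=\int\vartheta\,d\lambda_S$. By \eqref{JJ}, $\la\cT1,1\ra$ is the left side of \eqref{goal}.
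\end{proof}

\begin{coro}\label{cor-pell}
Let $S\subset\R^n$ be a convex body with $n\geq2$, and let $g\neq0$ be a polynomial that is nonnegative on $S$. Then
\[
\frac1{r(t)}\sum_{|\alpha|=t}g\,\big(P_\alpha^{g\lambda_S}\big)^2\ \longrightarrow\ 1\quad\text{in }L^1(\lambda_S).
\]
Hence, for every nonempty finite set $G$ of such polynomials, the quotient of the two sides of the generalized Pell's equation \eqref{pell} tends to $1$ in $L^1(\lambda_S)$.
\end{coro}

\begin{proof}
By \eqref{blmr}, $\mu=g\lambda_S$ satisfies Assumption \ref{ass}, so Theorem \ref{th-strong} applies. The quotient is a convex combination of the resulting sequences.
\end{proof}

\subsection{Asymptotics of the $\log\det$ criterion}
Let $\mathbf M_t(\mu)$ be the moment matrix of $\mu$, indexed by the monomials of degree at most $t$. For a real function $f$ put
\[
\Psi_t(f):=\log\frac{\det\mathbf M_t(e^f\mu)}{\det\mathbf M_t(\mu)},\qquad
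\mathcal V_S(f):=\int\sum_{k\geq1}k\,\big|\widehat{f\circ\gamma_\omega}(k)\big|^2\,d\nu(\omega),
\]
where the hat denotes Fourier coefficients.

\begin{coro}\label{cor-szego}
Let Assumption \ref{ass} hold.

{\rm(a)} If $n\geq2$ and $f$ is a bounded Borel function, then
\[
\Psi_t(f)-\Psi_{t-1}(f)=r(t)\int f\,d\lambda_S+o(r(t)).
\]

{\rm(b)} If $f\in C^1(\R^n)$, then
\[
\Psi_t(f)=\int f(x)K_t(x,x)\,d\mu(x)+\tfrac12\,r(t)\,\mathcal V_S(f)+o(r(t)).
\]
\end{coro}

\begin{proof}
Each measure $\mu^\tau:=e^{\tau f}\mu$ satisfies Assumption \ref{ass}. We mark the associated objects with a superscript $\tau$. We have $\frac d{d\tau}\Psi_t(\tau f)=\tr(\Pi^\tau_tf)$. So (a) follows from Theorem \ref{th-strong} and dominated convergence in $\tau\in[0,1]$. Differentiating again,
\[
\frac{d^2}{d\tau^2}\Psi_t(\tau f)=\|(1-\Pi_t^\tau)f\,\Pi_t^\tau\|_\HS^2=\frac12\iint(f(x)-f(y))^2K^\tau_t(x,y)^2\,d\mu^\tau d\mu^\tau .
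\]
This is at most $\operatorname{Lip}(f|_S)^2\sum_i\|A_i^\tau E_t^\tau\|^2_\HS\leq C\operatorname{Lip}(f|_S)^2\,r(t)$. By Taylor's formula and dominated convergence, it remains to show that $\|(1-\Pi_t)f\,\Pi_t\|^2_\HS/r(t)\to\mathcal V_S(f)$ for each measure satisfying Assumption \ref{ass}.

Both sides are squares of seminorms bounded by $C\operatorname{Lip}(f|_S)$, so we may assume that $f$ is a polynomial. Then $f(X(\theta))=\sum_ke^{\ii k\theta}R_k$, where $R_k$ is a combination of words of degree $k$ and $R_k(\gamma)=\widehat{f\circ\gamma}(k)$. Finally,
\[
\|(1-\Pi_t)f\,\Pi_t\|^2_\HS=\sum_{k\geq1}\sum_{j=0}^{k-1}\tr(E_{t-j}R_k^*R_k),
\]
and Theorem \ref{th-rakh} applies to each term.
\end{proof}

Computing such second order terms from limits of recurrence coefficients follows Breuer and Duits \cite{breuer-duits} in one variable. Bardenet and Hardy \cite{bardenet-hardy} did so for product measures on the box, with a different ordering of the monomials.

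\section{Some examples}

\subsection*{The interval and the box}
For $S=[-1,1]^n$, the Bernstein--Szeg\H{o} inequality in each coordinate gives $h(x,\xi)=\sum_i|\xi_i|\sqrt{1-x_i^2}$. The random ellipse is
\[
\gamma(\theta)=\big(\cos(\theta+\theta_1),\ldots,\cos(\theta+\theta_n)\big),
\]
with independent uniform phases $\theta_i$. Thus $|a_i|=1/2$ and $b=0$. For $n=1$, the words $A^*A$ and $B$ give \eqref{rakh-1}, which was not used in the proof.

\subsection*{The Euclidean ball}
The same inequality, applied to $\xi\cdot\gamma$, gives $h(x,\xi)^2\leq|\xi|^2-(x\cdot\xi)^2$. Equality is attained by projections of great circles of the unit sphere of $\R^{n+1}$. The random ellipse is the projection of a uniformly distributed great circle. For instance, under Assumption \ref{ass},
\[
\frac1{r(t)}\tr(E_tA_i^*A_k)\to\frac{\delta_{ik}}{2(n+1)} .
\]

\subsection*{Symmetric bodies}
The TV-screen $\{x_1^4+x_2^4\leq1\}$ and an intersection of two concentric ellipses were studied numerically in \cite{lasserre}, and the exact equation could not be confirmed for them. Corollary \ref{cor-pell} applies to both.

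Whenever $S=-S$, the ellipse $-\gamma_\omega(\theta+\pi)$ is a translate of $\gamma_\omega$ that belongs to $\cE$. So $b=0$ by Lemma \ref{unique}(a), and $\gamma_\omega(\theta)=x\cos\theta+v\sin\theta$. In particular $\|B_iE_t\|_\HS^2=o(r(t))$, even when $\mu$ is not symmetric.

\subsection*{A nonconvex set}
The recurrence $xp_k=p_{k+1}+(-1)^kp_k+p_{k-1}$, with $p_{-1}=0$ and $p_0=1$, defines the orthonormal polynomials of the measure
\[
d\mu_0=\frac1{2\pi}\sqrt{\frac{(5-x^2)(x+1)}{x-1}}\;dx\quad\text{on }\ \Sigma:=\{1\leq x^2\leq5\},
\]
as one sees from the periodic continued fraction. The measure $\mu_0\otimes\mu_0$ has an almost everywhere positive density on the basic semi-algebraic set $\Sigma\times\Sigma$. Nevertheless
\[
\frac1{t+1}\sum_{k=0}^t\iint x_1x_2\;p_k(x_1)^2\,p_{t-k}(x_2)^2\,d\mu_0\,d\mu_0=(-1)^t .
\]
So the traces in \eqref{eq-rakh} need not converge, and the measures in \eqref{strong} need not converge even weakly.

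\subsection{Discussion}
Three questions remain open. The first is to classify the sets on which \eqref{pell} holds exactly. Corollary \ref{cor-pell} shows that among convex bodies they cannot be distinguished at leading order. The second is whether \eqref{strong} holds pointwise in $\inte S$, or with a rate, for smooth weights. Our compactness arguments give neither. The third is to describe the limit points of the recurrence coefficients on nonconvex sets, where the last example shows that they can oscillate.

\section{Appendix}\label{appendix}

\begin{proof}[Proof of Lemma \ref{unique}]
We use the following observation. Let $\gamma$ be a maximizer, and suppose that $\gamma\pm\beta\in\cE$ with $\beta(0)=0$. Then $\gamma\pm\beta$ are both maximizers, so $\beta'(0)=0$.

(a) Two maximizers have the same value and derivative at $0$. So they can be written as $\gamma\pm(1-\cos\theta)y$, where $\gamma$ is their midpoint. For small $c>0$ we have $\gamma\pm c\,y\sin\theta\in\cE$. This holds near $\theta=0$ because $x\in\inte S$, and elsewhere because $c|\sin\theta|\leq1-\cos\theta$. The observation gives $y=0$. Next, if $\gamma_\omega+y\in\cE$, then $\gamma_\omega+\frac12(1-\cos\theta)y$ is a maximizer, so $y=0$.

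(b) By (a), the ellipses of $\cE$ with coefficients $a+u$ and $a-u$ have midpoint $\gamma_\omega$. Write them as $\gamma_\omega\pm\beta_1$. In the same way, $a\pm\ii u$ give ellipses $\gamma_\omega\pm\beta_2\in\cE$. Then $z:=(\beta_1-\ii\beta_2)/2$ has the form $z(\theta)=ue^{\ii\theta}+u'$. By convexity, $\gamma_\omega(\theta)+\re(\zeta z(\theta))\in S$ for all $\theta$ and all $|\zeta|\leq1$. Apply the observation to the ellipses $\beta=\re(c(1-e^{-\ii\theta})z)$ with $c\in\C$, $|c|\leq1/2$. This gives $z(0)=0$. Applying it next to $\beta=\re(cz)$ gives $u=0$.

(c) If $\re a$ and $\im a$ are dependent, then $\gamma_\omega$ runs along a nontrivial segment through $x\in\inte S$. Only the endpoints of this segment can lie on $\partial S$, and they are reached at two angles $\theta_*$ and $\theta_*+\pi$. In Lemma \ref{contact} we may therefore merge the $f_k$ into two functions $f_+$ and $f_-$, and part (a) of that lemma gives
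\[
(1-\cos\theta_*)\nabla f_++(1+\cos\theta_*)\nabla f_-=0,\qquad\sin\theta_*\,(\nabla f_+-\nabla f_-)=-\xi .
\]
So $\nabla f_+$ and $\nabla f_-$ are nonzero multiples of $\xi$, with opposite signs. Hence the two endpoints maximize and minimize $y\mapsto\xi\cdot y$ on $S$. For almost every direction of $\xi$ these two points are unique, because the support function of $S$ is differentiable almost everywhere. Then $x$ lies on a segment determined by that direction. For $n\geq2$, Fubini's theorem shows that such pairs $(x,\xi)$ form a $\nu$-null set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{layer}]
In this proof $\mu$ is Lebesgue measure on $S$. Integrating Lemma \ref{bulk} in $\xi$ recovers the known fact \cite{bbwn} that $K_t(x,x)\mu/s(t)\to\lambda_S$ weakly.

We may assume that $B(0,r_0)\subset S\subset B(0,R_0)$ and that $\varepsilon\leq r_0/4$. Put $\varrho:=1-2\varepsilon/r_0$. Every point of $S_\varepsilon:=\{x\in S:d(x)\leq\varepsilon\}$ is at distance at least $\varepsilon$ from $\varrho S$. By separation and compactness, there are affine functions $l_1,\ldots,l_N$ with $|l_i|\leq1$ on $\varrho S$ and $\max_il_i\geq1+\varepsilon/(2R_0)$ on $S_\varepsilon$. For an integer $p\geq1$ let
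\[
Q:=\frac1{N+1}\Big(1+\sum_iT_p(l_i)^2\Big).
\]
Then $Q\leq1$ on $\varrho S$ and $Q\geq1/(N+1)$ everywhere. On $S_\varepsilon$ we have $Q\geq e^{cp\sqrt\varepsilon}/(4N+4)$, where $c>0$ depends only on $S$.

For a finite-dimensional space $F$ of polynomials, let $\delta(F)$ be the quotient of the Gram determinants of a basis of $F$ in $L^2(S)$ and in $L^2(\varrho S)$. The first norm dominates the second, so by interlacing $\delta(F)$ increases with $F$. Take $t=2pk$. Then $Q^k\R[x]_t\subset\R[x]_{2t}$, and scaling gives
\[
\log\delta(Q^k\R[x]_t)\leq\log\delta(\R[x]_{2t})=\sum_{|\alpha|\leq2t}(2|\alpha|+n)\log\frac1\varrho\leq C\varepsilon\,t\,s(t).
\]
On the other hand, since $Q\leq1$ on $\varrho S$,
\[
\log\delta(Q^k\R[x]_t)\geq\log\frac{\det\mathbf M_t(Q^{2k}\mu)}{\det\mathbf M_t(\mu)}\geq2k\int_SK_t(x,x)\log Q(x)\,dx .
\]
The last step is Jensen's inequality, applied in a $\mu$-orthonormal basis that is also orthogonal for $Q^{2k}\mu$. Letting $k\to\infty$ gives $\int\log Q\,d\lambda_S\leq C\varepsilon p$. Therefore
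\[
cp\sqrt\varepsilon\,\lambda_S(S_\varepsilon)-\log(4N+4)\leq C\varepsilon p .
\]
Divide by $p$ and let $p\to\infty$.
\end{proof}

\end{document}
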